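\documentclass[12pt, reqno]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage{hyperref}

\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\leg}[2]{\left(\tfrac{#1}{#2}\right)}
\newcommand{\PP}{\mathcal{P}}

\title[Finitely many powers from products in progression]{Finitely many powers from products of terms in progression}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{11D61, 11D41, 11G05, 11N35}
\keywords{Diophantine equations, products of terms in arithmetic progression, Frey curves, quadratic characters}

\allowdisplaybreaks

\begin{document}

\begin{abstract}
We show that the equation
\begin{align*}
n(n+d)\cdots(n+(k-1)d)=y^\ell
\end{align*}
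has only finitely many solutions in positive integers $n,d,k,y,\ell$ with $\gcd(n,d)=1$, $k\geq 4$, and $\ell\geq 2$. None of the five variables is fixed. Bennett treated $k\leq 15177$, and Xu recently excluded all sufficiently large $k$. We settle the lengths in between by bounding the prime exponent for every $k\geq 15000$. The main new ingredient is a relation, obtained from point counts modulo $8$, among the elliptic curves that level lowering attaches to different triples of terms.
\end{abstract}

\maketitle

\section{Introduction}

By a theorem of Erd\H{o}s and Selfridge \cite{ES}, no product of two or more consecutive positive integers is a perfect power. The corresponding problem for arithmetic progressions concerns the equation
\begin{align}\label{eq:erdos}
n(n+d)\cdots(n+(k-1)d)=y^\ell, \qquad \gcd(n,d)=1,
\end{align}
in positive integers with $\ell\geq2$. There are infinitely many solutions with $(k,\ell)=(3,2)$. A conjecture attributed to Erd\H{o}s asserts that there are none when $k$ is large, and one expects that there are none when $k\geq4$ (see \cite[Section 1]{Pratt26}).

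Most of what is known concerns either short or extremely long progressions. Gy\H{o}ry, Hajdu, and Pint\'er \cite{GHP} showed that \eqref{eq:erdos} has no solutions with $4\leq k\leq34$. Bennett, Bruin, Gy\H{o}ry, and Hajdu \cite{BBGH} showed that it has finitely many with $4\leq k\leq 82$, and Bennett \cite{Ben18} extended this to $4\leq k\leq 15177$. (For short products with a term missing, see \cite{Ben23,Pratt25}.) At the other end, Bennett and Siksek \cite{BS} proved that a prime exponent satisfies $\ell\leq\exp(10^k)$ once $k$ exceeds an absolute constant, so that each such $k$ admits finitely many solutions. Pratt \cite{Pratt26} excluded $\ell\leq(\log\log k)^{1/5}$ for large $k$, and Xu \cite{Xu} then excluded all $\ell$ for large $k$.

These results leave a wide gap. The constant of Bennett and Siksek has not been computed, but it exceeds $\exp(10^6)$ (see \cite{Ben18}), and they remark in \cite[Section 11]{BS} that reaching the remaining lengths seems to require new ideas. For $k$ in the gap it was not known whether \eqref{eq:erdos} has finitely many solutions. We close the gap, with the following consequence.

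\begin{theorem}\label{thm:finite}
Equation \eqref{eq:erdos} has only finitely many solutions in positive integers $n,d,k,y,\ell$ with $k\geq4$ and $\ell\geq2$.
\end{theorem}

In particular, the exponent is bounded by a constant that does not depend on $k\geq 4$. Theorem \ref{thm:finite} follows on combining the work of Bennett and Xu with the next theorem, whose proof occupies this paper. We write $P(b)$ for the largest prime factor of $b$, with $P(\pm1)=1$.

\begin{theorem}\label{thm:main}
Let $k\geq15000$. There is an effectively computable $\ell_0(k)$ such that, for every prime $\ell>\ell_0(k)$, the equation
\begin{align}\label{eq:main}
\prod_{j=0}^{k-1}(n+jd)=by^\ell
\end{align}
has no solutions in integers with $by\neq0$, $d\geq1$, $\gcd(n,d)=1$, and $P(b)\leq k/3$.
\end{theorem}

The deduction of Theorem \ref{thm:finite} uses Faltings's theorem, so it gives no bound on $n$ or $d$. Whether the finite set in Theorem \ref{thm:finite} is empty remains open.

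Our starting point is the method of Bennett and Siksek. They use Frey curves to show that the primes in $(k/2,k]$ divide $d$. To a three-term progression of indices they then attach a quadratic character that is biased on these primes, and they finish with Roth's theorem, character sums, and the large sieve. The conductors of these characters are too large for such an argument to work at moderate $k$. We instead compare the curves attached to \emph{all} triples of indices. This produces one character for each single index, with conductor typically no larger than about $k$, and all of these characters agree up to sign on the primes in $(k/3,k]$. We carry out no machine computation, but we use published computations of Rosser and Schoenfeld \cite{RS}, Dybizba\'nski \cite{Dyb}, and Platt \cite{Platt}.

\subsection{Outline of the paper}

In Section \ref{sec:prelim} we deduce Theorem \ref{thm:finite} from Theorem \ref{thm:main}. We then factor the terms of a solution to \eqref{eq:main}, and attach to each term an odd squarefree coefficient $\alpha_j$. We show that the $\alpha_j$ are small on average (Lemma \ref{lem:average}), but that not too many are equal to one (Lemma \ref{lem:ones}).

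In Section \ref{sec:characters} we prove the key result, Proposition \ref{prop:characters}, which says that the quadratic characters attached to the $\alpha_j$ agree on the primes in $(k/3,k]$.

In Section \ref{sec:proof} we deduce that the $\alpha_j$ take very few small values (Proposition \ref{prop:few}), and we show that this contradicts the results of Section \ref{sec:prelim}.

\section{Preliminaries and proof strategy}\label{sec:prelim}

\begin{proof}[Proof of Theorem \ref{thm:finite} assuming Theorem \ref{thm:main}]
Fix $k\geq15000$ and a prime $\ell$. In a solution to \eqref{eq:erdos}, a prime greater than $k$ divides at most one term, so the terms lie in a fixed finite subset of $\mathbb{Q}^\times/\mathbb{Q}^{\times\ell}$. Hence $n/d$ is the $X$-coordinate of a rational point on one of finitely many curves
\begin{align*}
cY^\ell=\frac{X(X+1)(X+2)}{(X+3)(X+4)(X+5)}.
\end{align*}
These have genus $2\ell-2\geq2$, so there are finitely many pairs $(n,d)$ by Faltings's theorem \cite{Fal}. Every solution gives a solution with prime exponent, and Theorem \ref{thm:main} leaves finitely many prime exponents. Each pair $(n,d)$ allows finitely many pairs $(y,\ell)$. Thus \eqref{eq:erdos} has finitely many solutions for each fixed $k\geq15000$.

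Bennett \cite{Ben18} proved that \eqref{eq:erdos} has finitely many positive solutions with $\ell\geq2$ and $4\leq k\leq15177$, so we have finiteness for every fixed $k\geq4$. Finally, by \cite[Theorem 1.1]{Xu}, there is an absolute constant $k_0$ such that \eqref{eq:erdos} has no positive solutions with $k\geq k_0$ and $\ell\geq2$.
\end{proof}

From now on we fix $k\geq15000$. We put $L=\log k$, and we let $\PP$ be the set of primes in $(k/3,k]$. We use the following estimates from \cite[Theorems 1, 9, 10, and 13]{RS}. For $x>1$,
\begin{align}\label{eq:RS1}
\pi(x)<\frac{x}{\log x}\Big(1+\frac{3}{2\log x}\Big),\quad \theta(x)<1.02x,\quad \psi(x)-\theta(x)<1.43\sqrt{x}.
\end{align}
Moreover,
\begin{align}\label{eq:RS2}
\theta(x)>0.97x \quad (x\geq5000),\qquad \theta(x)>0.98x\quad(x\geq7500).
\end{align}
In particular, $|\PP|\geq0.64k/L$.

The next lemma is a standard form of the modular method (compare \cite{Kraus} and \cite{BS}).

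\begin{lemma}\label{lem:lowering}
Let $X\geq k$. There is an effectively computable $\ell_1(k,X)\geq 163$ such that the following holds for all primes $\ell>\ell_1(k,X)$. Let $E/\mathbb{Q}$ be an elliptic curve with minimal discriminant $\Delta_E$. Let $M$ be obtained from its conductor by removing the primes $p$ of multiplicative reduction with $\ell\mid v_p(\Delta_E)$, and assume $P(M)\leq k$. Then there is an elliptic curve $F/\mathbb{Q}$ of conductor dividing $M$ such that, at every prime $p\leq X$ with $p\nmid M$, the curve $E$ has good reduction and $\#E(\mathbb{F}_p)=\#F(\mathbb{F}_p)$. If $E$ has full rational $2$-torsion, we may choose $F$ with full rational $2$-torsion.
\end{lemma}
\begin{proof}
As $\ell>163$, the module $E[\ell]$ is irreducible \cite{Mazur}. By modularity \cite{BCDT} and level lowering \cite{Rib90}, there are a weight two newform $f$ with trivial character and level dividing $M$, and a prime $\lambda\mid\ell$ of its coefficient field, with the following property. For $p\nmid\ell M$, the coefficient $a_p(f)$ is congruent modulo $\lambda$ to $a_p(E)$ if $E$ has good reduction at $p$, and to $\pm(p+1)$ otherwise. Since $M$ divides $2^83^5(k!)^2$, the form $f$ belongs to a computable finite list.

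Each irrational form in the list has $a_p(f)\notin\mathbb{Q}$ for some prime $p>k$, and the congruence at this prime bounds $\ell$. So for large $\ell$ the form $f$ corresponds to an elliptic curve $F$. If $\ell>(\sqrt X+1)^2$, the Hasse bound and the congruences give the assertions about $p\leq X$.

Enlarge $X$ so that each rational form in the list with $4\nmid p+1-a_p(f)$ for some prime $p>k$ has such a prime below $X$. If $E$ has full $2$-torsion, it follows that $4\mid\#F(\mathbb{F}_p)$ for all $p>k$. By \cite[Theorem 2]{Katz}, some curve isogenous to $F$ has a subgroup of order $4$ consisting of rational points. If this subgroup is cyclic, the quotient by its subgroup of order $2$ has full rational $2$-torsion.
\end{proof}

Choose $X$ so that every assignment of signs to $-1$ and the primes up to $k$ is given by the Legendre symbol of some prime in $(k,X]$. We prove Theorem \ref{thm:main} with $\ell_0(k)=\ell_1(k,X)$. \emph{For the rest of the paper we assume that \eqref{eq:main} has a solution as in Theorem \ref{thm:main}, with $\ell>\ell_0(k)$ prime.}

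We write $N_j=n+jd$, and an \emph{index} is an integer $0\leq j\leq k-1$. Since $\gcd(N_i,N_j)$ divides $i-j$, for each index $j$ we may write
\begin{align}\label{eq:factor}
N_j=e_ja_jx_j^\ell,
\end{align}
where $|e_j|$ is a power of two, $a_j$ is odd and positive with $P(a_j)\leq k$, and the $x_j$ are pairwise coprime positive integers free of primes up to $k$. We let $\alpha_j$ be the squarefree part of $a_j$.

The first two cases in the next proof follow Bennett and Siksek \cite{BS}.

\begin{lemma}\label{lem:divide d}
Every prime in $\PP$ divides $d$.
\end{lemma}
\begin{proof}
Suppose $p\in\PP$ and $p\nmid d$. Then $p$ divides one, two, or three terms, and the sum of their valuations is a positive multiple of $\ell$. We construct an identity $U-V=cw^2$. Replacing $n$ by $-n-(k-1)d$ reverses the terms and changes their signs, and we do this when convenient.

If $p$ divides only $N_r$, we may assume $r+2<k$, and we use
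\begin{align*}
N_{r+1}^2-N_rN_{r+2}=d^2.
\end{align*}
If $p$ divides only $N_r$ and $N_{r+p}$, we use
\begin{align*}
N_{r+1}N_{r+p-1}-N_rN_{r+p}=(p-1)d^2.
\end{align*}
If $p$ divides three terms, then two of them have valuation one. Let $N_r$ be the other, so that $\ell\mid v_p(N_r)+2$. We may assume that $N_r$ is the first or the second of the three, and we put $e=1$ or $e=-1$, respectively. We use
\begin{align*}
(p+2e)^2N_{r+e}N_{r+p+e}-p^2N_rN_{r+p+2e}=(1+ep)(N_{r+e}+N_{r+p+e})^2.
\end{align*}

In each case $P(c)\leq k$, $p\nmid cU$, and $v_p(V)$ is a positive multiple of $\ell$. A prime greater than $k$ divides at most one of $U$ and $V$, to a power divisible by $\ell$. The curve $v^2=u^3+2cwu^2+cUu$ has discriminant $-64c^3U^2V$ and $c_4=16c(U-4V)$. It therefore has multiplicative reduction at $p$, while the integer $M$ of Lemma \ref{lem:lowering} satisfies $P(M)\leq k$ and $p\nmid M$. This contradicts Lemma \ref{lem:lowering}.
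\end{proof}

We now discard a few indices.

\begin{definition}\label{def:J}
Let $q\leq k$ be an odd prime. An index $j$ is \emph{$q$-isolated} if $q^{v_q(N_j)}$ divides at most two terms. If $q\nmid d$, fix an index $j_q$ at which $v_q(N_j)$ is maximal. Let $J$ be the set of indices $j$ such that:
\begin{itemize}
\item $j$ is not $q$-isolated, and $j\neq j_q$, for every $q$,
\item $N_j$ is divisible by none of $379$, $383$, $397$, $401$, and $15015$.
\end{itemize}
\end{definition}

The primes $379,383,397,401$ represent the four odd classes modulo $8$, and $15015=3\cdot5\cdot7\cdot11\cdot13$.

A prime $q\mid d$ removes no index in the first condition. If $q\nmid d$, then $q\leq k/3$ by Lemma \ref{lem:divide d}, so $q$ divides at least three terms. Let $q^v$ be the least power of $q$ dividing at most two terms. The $q$-isolated indices are those with $q^v\mid N_j$, and if there are any then $j_q$ is one of them. So $q$ removes at most two indices, and only one if $q^2\geq k$. By \eqref{eq:RS1},
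\begin{align}\label{eq:size J}
k-|J|\leq\pi(k/3)+\pi(\sqrt k)+0.0104k+5<0.06k.
\end{align}

The next lemma is a version of the deletion argument of Erd\H{o}s used in \cite{ES}.

\begin{lemma}\label{lem:average}
We have $\sum_{j\in J}\log\alpha_j\leq k(L-3)$.
\end{lemma}
\begin{proof}
For an odd prime $q\leq k/3$ with $q\nmid d$, let $n_m$ count the indices $j\neq j_q$ with $q^m\mid N_j$. Then
\begin{align}\label{eq:nm}
\lfloor k/q^m\rfloor-1\leq n_m\leq\lfloor k/q^m\rfloor,\qquad \#\{j\in J:q\mid\alpha_j\}\leq n_1-n_2+n_3.
\end{align}
The last count is therefore at most $v_q(k!)$, and also at most $v_q(k!)-2k/q^2+3$. Both bounds hold trivially when $q\mid d$. Using the second bound for $q\leq13$, we find that the sum in the lemma is at most
\begin{align*}
\log k!-v_2(k!)\log2-\sum_{p\in\PP}\Big\lfloor\frac kp\Big\rfloor\log p-2k\sum_{3\leq q\leq13}\frac{\log q}{q^2}+3\log15015.
\end{align*}
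Here $\log k!\leq kL-k+L$ and $v_2(k!)\log2\geq k\log2-L-1$. The sum over $\PP$ is $\theta(k)+\theta(k/2)-2\theta(k/3)\geq0.79k$, and the sum over primes $q$ exceeds $0.261$. The total is at most $k(L-3.005)+2L+30\leq k(L-3)$.
\end{proof}

To bound the number of indices with $\alpha_j=1$ we use the absence of three-term progressions, as in \cite[Lemma 2.1]{Xu}.

\begin{lemma}\label{lem:ones}
At most $0.305k$ indices $j\in J$ have $\alpha_j=1$.
\end{lemma}
\begin{proof}
We claim that no indices $i<j<r$ with $i+r=2j$ have $a_i=a_j=a_r$. Otherwise, removing the common factor from $N_i-2N_j+N_r=0$ gives an equation $u^\ell+2^mv^\ell+w^\ell=0$ with $0\leq m<\ell$ and nonzero, pairwise coprime summands. By Wiles \cite{Wiles} for $m=0$, Darmon and Merel \cite{DM} for $m=1$, and Ribet \cite{Rib97} for $m\geq2$, the summands are $\pm(1,1,-2)$ in some order. Hence $N_j-N_i$ is $0$ or $\pm3N_j$. Since $d\geq1$ is coprime to $N_j$, this gives $d\mid3$, contrary to Lemma \ref{lem:divide d}.

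A subset of $\{1,\ldots,120\}$ with no three-term progression has at most $30$ elements \cite{Dyb}. Thus a residue class modulo $m$ contains at most $k/(4m)+30$ indices with a given value of $a_j$. If $\alpha_j=1$, then $a_j=s^2$ with $s$ odd, and $s$ determines $j$ modulo $s^2$. By \eqref{eq:nm}, at most $k/q^2$ indices in $J$ have $s$ divisible by a given prime $q$. Recall also that $\sum_q q^{-2}<0.45225$, the sum being over all primes.

If $3\mid d$, then either $s\in\{1,5,7\}$, or $s$ is divisible by $25$, $35$, $49$, or a prime $q\geq11$. The number of indices is at most
\begin{align*}
\frac k4\Big(1+\frac1{25}+\frac1{49}\Big)+k\Big(\frac1{25^2}+\frac1{35^2}+\frac1{49^2}+\sum_{q\geq11}\frac1{q^2}\Big)+93<0.2987k+93.
\end{align*}
If $3\nmid d$, then the indices with $s=1$ lie in two classes modulo $3$, and any $s>3$ is divisible by $9$ or by a prime $q\geq5$. The number of indices is at most
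\begin{align*}
\frac k6+\frac k{36}+k\Big(\frac1{81}+\sum_{q\geq5}\frac1{q^2}\Big)+91<0.298k+91.
\end{align*}
Both bounds are less than $0.305k$.
\end{proof}

We can now describe the strategy. For $p\in\PP$ all the terms $N_j$ are congruent modulo $p$. If the $x_j$ were squares, then $\leg{e_j\alpha_j}{p}$ would not depend on $j$. Very few small squarefree integers can share their Legendre symbols at so many primes, and this would conflict with Lemmas \ref{lem:average} and \ref{lem:ones}. As $\ell$ is odd, \eqref{eq:factor} alone says nothing about $\leg{x_j}{p}$. We show next that modularity nevertheless forces the $x_j$ to behave like squares, apart from a common factor, signs, and characters modulo $8$.

\section{Quadratic characters of the coefficients}\label{sec:characters}

This section is devoted to the following result.

\begin{proposition}\label{prop:characters}
There are signs $\epsilon_j$ and Dirichlet characters $\kappa_j$ modulo $8$ such that, for each $p\in\PP$, the value $\epsilon_j\kappa_j(p)\leg{p}{\alpha_j}$ is the same for all $j\in J$.
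\end{proposition}

\subsection{Point counts modulo $8$}

We define $\Phi(s;a,b,c)\in\mathbb{F}_2$ for signs $s,a,b,c$ as follows. We put $\Phi(1;a,b,c)=1$ exactly when at least two of $a,b,c$ equal $1$. We put $\Phi(-1;a,b,c)=1$ exactly when $a,b,c$ are not all equal. If the four signs are $(-1)^{z_0},\ldots,(-1)^{z_3}$, then
\begin{align}\label{eq:Phi}
\Phi=z_1z_2+z_2z_3+z_3z_1+z_0(z_1+z_2+z_3)+z_0+1.
\end{align}
It will be essential that this polynomial has degree two.

\begin{lemma}\label{lem:mod8}
Let $A+B+C=0$ in integers, and let $p\nmid 2ABC$ be prime. The number of $\mathbb{F}_p$-points on $E_{A,B}:v^2=u(u-A)(u+B)$ is divisible by $8$ if and only if $\Phi\big(\leg{-1}{p};\leg Ap,\leg Bp,\leg Cp\big)=1$.
\end{lemma}
\begin{proof}
The curve has full $2$-torsion, so $8$ divides the number of points if and only if some point $(e,0)$ is a double. By $2$-descent, $(e,0)$ is a double if and only if $e-e'$ is a square for both of the other roots $e'$. The three pairs of differences are $(-A,B)$, $(-C,A)$, and $(-B,C)$. One of them consists of squares exactly when $\Phi=1$.
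\end{proof}

We multiply vectors of signs coordinatewise. Fix a sign $s$, and say that $\delta\in\{\pm1\}^3$ \emph{preserves} $\mathbf v\in\{\pm1\}^3$ if $\Phi(s;\delta\mathbf v)=\Phi(s;\mathbf v)$. This depends only on the pair $\pm\mathbf v$, which we call the \emph{pattern} of $\mathbf v$. There are four patterns.

\begin{lemma}\label{lem:signs}
\textup{(i)} Let $\delta_1,\delta_2$ be signs. Suppose that each pattern is preserved by $(\delta_1,\delta_2,1)$ or by $(\delta_1,\delta_2,-1)$. Then $\delta_1=\delta_2$, and if $s=1$ then $\delta_1=\delta_2=1$.

\textup{(ii)} If $(\delta_1,\delta_2,\delta_3)$ preserves both $(a,1,c)$ and $(a,-1,c)$, then $\delta_1=\delta_3$.
\end{lemma}
\begin{proof}
(i) If $s=-1$, consider $(1,1,1)$. If $s=1$ and $\delta_1=-1$, then $(1,-\delta_2,1)$ is not preserved. So $\delta_1=1$ in this case, and $\delta_2=1$ by symmetry.

(ii) The value $\Phi(s;a,b,c)$ is independent of $b$ if and only if $ac=s$. Hence $ac=s$ if and only if $\delta_1\delta_3ac=s$.
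\end{proof}

\begin{lemma}\label{lem:patterns}
Let $p$ be an odd prime, and let $i,j$ be indices with $p\nmid(i-j)N_iN_j$. For each pattern, there are at least $(p-9)/4$ classes $r$ modulo $p$ for which the Legendre symbols of
\begin{align}\label{eq:triple}
(j-r)N_i,\qquad(r-i)N_j,\qquad(i-j)N_r
\end{align}
are nonzero and have this pattern.
\end{lemma}
\begin{proof}
The three numbers sum to zero, so they are proportional to $(-\lambda,\lambda-1,1)$, where $\lambda=(r-j)N_i/((i-j)N_r)$. The map $r\mapsto\lambda$ is a bijection of $\mathbb{P}^1(\mathbb{F}_p)$. At least $(p-5)/4$ elements $\lambda\neq0,1$ of $\mathbb{F}_p$ have prescribed values of $\leg{\lambda}{p}$ and $\leg{\lambda-1}{p}$, and at most one of them comes from $r=\infty$.
\end{proof}

\subsection{The curves attached to triples}

Let $\tau=(i,j,r)$ be a triple of distinct indices. Dividing the numbers \eqref{eq:triple} by their greatest common divisor gives pairwise coprime integers
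\begin{align*}
A=u_1x_i^\ell,\qquad B=u_2x_j^\ell,\qquad C=u_3x_r^\ell
\end{align*}
with $A+B+C=0$ and $P(u_1u_2u_3)\leq k$. We say that $\tau$ is \emph{good} at an odd prime $q\leq k$ if $q\nmid u_1u_2u_3$. Equivalently, the numbers \eqref{eq:triple} have the same $q$-adic valuation.

The curve $E_{A,B}$ has discriminant $16(ABC)^2$, and this model is minimal and semistable at odd primes. So Lemma \ref{lem:lowering} applies and gives a curve with full $2$-torsion. Write this curve as $E_{A',B'}$ with integers $A',B'$ whose greatest common divisor is squarefree, and put $C'=-A'-B'$. Then $E_{A',B'}$ has bad reduction at every odd prime dividing $A'B'C'$. Hence
\begin{align}\label{eq:support}
\text{every odd prime dividing } A'B'C' \text{ divides } u_1u_2u_3.
\end{align}

A \emph{sign character} is a homomorphism $\chi$ to $\{\pm1\}$ from the group generated by $-1$ and the primes up to $k$. The sign characters form an $\mathbb{F}_2$-vector space, with one coordinate for each generator. We say that $\chi$ \emph{matches} an odd prime $p$ if it agrees with $\leg{\cdot}{p}$ on every generator other than $p$. The \emph{class} of $\chi$ is the $c\in\{1,3,5,7\}$ such that $\chi(-1)=\leg{-1}{p}$ and $\chi(2)=\leg2p$ for primes $p\equiv c\pmod 8$.

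For a sign character $\chi$ and a vector of signs $\eta=(\eta_0,\ldots,\eta_{k-1})$, define
\begin{align*}
G_\tau(\chi,\eta)&=\Phi\big(\chi(-1);\chi(u_1)\eta_i,\chi(u_2)\eta_j,\chi(u_3)\eta_r\big),\\
H_\tau(\chi)&=\Phi\big(\chi(-1);\chi(A'),\chi(B'),\chi(C')\big).
\end{align*}
If $\chi(-1)=-1$, then $G_\tau(\chi,-\eta)=G_\tau(\chi,\eta)$. We write $\eta(p)$ for the vector with entries $\leg{x_j}{p}$.

\begin{lemma}\label{lem:GH}
\textup{(i)} For fixed $\eta$, both $G_\tau(\chi,\eta)$ and $H_\tau(\chi)$ are polynomials of degree at most two in the coordinates of $\chi$. If $\tau$ is good at $q$, neither depends on $\chi(q)$.

\textup{(ii)} If $\chi$ matches an odd prime $p\leq k$, and $\tau$ is good at $p$, then $G_\tau(\chi,\eta(p))=H_\tau(\chi)$.

\textup{(iii)} For every $\chi$ there is a vector $\eta$ such that $G_\tau(\chi,\eta)=H_\tau(\chi)$ for all $\tau$.
\end{lemma}
\begin{proof}
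Part (i) follows from \eqref{eq:Phi} and \eqref{eq:support}. Part (ii) follows from Lemmas \ref{lem:lowering} and \ref{lem:mod8}, since $\ell$ is odd. For (iii), our choice of $X$ gives a prime $p\in(k,X]$ that $\chi$ matches. By Lemma \ref{lem:lowering}, every $E_{A,B}$ has good reduction at $p$, so $p$ divides no $x_j$. The same two lemmas show that we may take $\eta=\eta(p)$.
\end{proof}

We call a vector as in (iii) \emph{admissible} for $\chi$.

\subsection{Changing a character at one prime}

The next lemma will show that an admissible vector barely changes when $\chi$ is changed at one odd prime.

\begin{lemma}\label{lem:step}
Let $p\in\{379,383,397,401\}$. Let $q\leq k$ be an odd prime, and let $q'$ be either $1$ or an odd prime with $q'\leq k$ and $q'\neq q$. Let $\chi$ agree with $\leg{\cdot}{p}$ on all generators other than $p$ and $q'$. Let $\eta,\eta'$ be vectors of signs such that:
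\begin{itemize}
\item $\eta\,\eta(p)$ is constant on the indices $r$ with $\gcd(N_r,pq')=1$,
\item $G_\tau(\chi,\eta)=G_\tau(\chi,\eta')$ for every $\tau$ that is good at $q$.
\end{itemize}
Then $\delta=\eta\eta'$ is constant on the indices $i$ that satisfy $p\nmid N_i$ and are not $q$-isolated. If $\chi(-1)=1$, the constant is $1$.
\end{lemma}
\begin{proof}
We consider pairs of indices $i,j$ with $p\nmid(i-j)N_i$, of three types:
\begin{itemize}
\item[(a)] $q\nmid(i-j)N_iN_j$, and either $q\geq5$ or $q\mid d$,
\item[(b)] $q=3$, $3\nmid dN_i$, and $v_3(i-j)=1$,
\item[(c)] $v_q(N_i)=v_q(N_j)=v_q(i-j)\geq1$.
\end{itemize}

\emph{Step 1: completing a pair to a triple.} Given such a pair, we impose the following conditions on a third index $r$. At each of $q,q'$ that is at least $5$, we require that this prime does not divide $(r-i)(r-j)N_r$. If $q'=3$, we require $r$ to lie in a fixed class modulo $9$, chosen so that $3\nmid N_r$ and $r\not\equiv i,j\pmod9$. If $q=3$, we again fix a class modulo $9$. We choose it so that $r\not\equiv i,j\pmod3$ in type (a), so that $r\equiv2j-i\pmod9$ in type (b), and so that $3\nmid N_r$ in type (c). In every case $(i,j,r)$ is good at $q$. If $q'\neq1$, then $q'\nmid N_r$, and $v_{q'}(r-i)$ and $v_{q'}(r-j)$ do not depend on $r$.

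Every class $r$ modulo $p$ with $p\nmid(r-i)(r-j)N_r$ contains an index satisfying these conditions. Indeed, a condition at $p$ itself is automatic. Since $k\geq36p$, the class contains $36$ indices in progression with difference $p$. A prime at least $5$ excludes at most three classes. If one of $q,q'$ is $3$ or $5$, take four successive members of the progression lying in one permitted class modulo $9$ or $5$, respectively. The other prime excludes at most three of them. Otherwise, at most six of any seven successive members are excluded.

For the indices $r$ just found, $\chi(e_ra_r)\eta_r$ is a fixed sign times $\leg{N_r}{p}$. The vector $\mathbf v_r=(\chi(u_1)\eta_i,\chi(u_2)\eta_j,\chi(u_3)\eta_r)$ therefore has the pattern of
\begin{align}\label{eq:pattern}
\Big(\sigma_1\leg{j-r}{p},\ \sigma_2\leg{r-i}{p},\ \sigma_3\leg{N_r}{p}\Big),
\end{align}
where the signs $\sigma_1,\sigma_2,\sigma_3$ do not depend on $r$. By hypothesis, $(\delta_i,\delta_j,\delta_r)$ preserves $\mathbf v_r$, with $s=\chi(-1)$. If $p\nmid N_j$, then all four patterns occur, by Lemma \ref{lem:patterns}. If $p\mid N_j$, then $N_r\equiv(r-j)d\pmod p$. In that case the product of the first and third entries of \eqref{eq:pattern} is constant, while the product of the first and second takes both signs. In either case,
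\begin{align}\label{eq:two patterns}
\text{the patterns of } (a,1,c) \text{ and } (a,-1,c) \text{ both occur for some } a,c.
\end{align}

\emph{Step 2: indices with $q\nmid N_i$.} Let $R$ be the set of indices with $\gcd(N_i,pq)=1$. If $i,j\in R$ form a pair of type (a) or (b), then Lemma \ref{lem:signs}(i) gives $\delta_i=\delta_j$, with common value $1$ if $\chi(-1)=1$.

Suppose $q\geq5$ or $q\mid d$. Given two elements of $R$, the count in Step 1 gives a third that is incongruent to both of them modulo $p$ and modulo $q$. Hence $\delta$ is constant on $R$. Now suppose $q=3$ and $3\nmid d$. Given two elements of $R$ in the same class modulo $3$, there is a third in that class that is incongruent to both modulo $p$ and modulo $9$. Hence $\delta$ is constant on each of the two classes modulo $3$ in $R$.

\emph{Step 3: indices with $q\mid N_i$.} Suppose that $p\nmid N_i$, that $v=v_q(N_i)\geq1$, and that $i$ is not $q$-isolated. Then $N_i$ is one of three successive terms among those divisible by $q^v$. At most one of the three is divisible by $q^{v+1}$. So there is an index $j$ with $|i-j|\in\{q^v,2q^v\}$ and $v_q(N_j)=v$. Since $q\neq p$, the pair $i,j$ is of type (c).

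The indices $r$ found in Step 1 lie in $R$, and lie in one class modulo $3$ if $q=3$. They therefore have a common value $\delta_r$. By \eqref{eq:two patterns} and Lemma \ref{lem:signs}(ii), we have $\delta_i=\delta_r$. If $q=3$ and $3\nmid d$, such indices $i$ exist, and we are free to take $r$ in either class of $R$ modulo $3$. So the values of $\delta$ on these two classes agree. This proves the lemma.
\end{proof}

\subsection{Proof of Proposition \ref{prop:characters}}

Fix $c\in\{1,3,5,7\}$. We first construct a vector $\eta^c$ such that
\begin{align}\label{eq:one vector}
G_\tau(\chi,\eta^c)=H_\tau(\chi)\quad\text{for all $\chi$ of class $c$ and all triples $\tau$ in $J$.}
\end{align}
Let $p$ be the prime in $\{379,383,397,401\}$ with $p\equiv c\pmod8$. Let $\chi_0$ match $p$, and let $\eta^c$ be admissible for $\chi_0$. By Lemma \ref{lem:GH}(ii), we have $G_\tau(\chi_0,\eta^c)=G_\tau(\chi_0,\eta(p))$ whenever $\tau$ is good at $p$. By Lemmas \ref{lem:patterns} and \ref{lem:signs}(i), the vector $\eta^c\eta(p)$ has equal entries at $i$ and $j$ whenever $p\nmid(i-j)N_iN_j$. Hence it is constant on the indices with $p\nmid N_j$.

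Let $q_1,q_2\leq k$ be distinct odd primes. Obtain $\chi_1$ from $\chi_0$ by changing the sign at $q_1$, and obtain $\chi_2$ from $\chi_1$ by changing the sign at $q_2$. Let $\eta'$ and $\eta''$ be admissible for $\chi_1$ and $\chi_2$. If $\tau$ is good at $q_1$, then Lemma \ref{lem:GH}(i) gives
\begin{align*}
G_\tau(\chi_0,\eta')=G_\tau(\chi_1,\eta')=H_\tau(\chi_1)=H_\tau(\chi_0)=G_\tau(\chi_0,\eta^c).
\end{align*}
We apply Lemma \ref{lem:step} to $\chi_0,\eta^c,\eta'$ with $(q,q')=(q_1,1)$. Its conclusion shows in particular that $\eta'\eta(p)$ is constant on the indices with $\gcd(N_r,pq_1)=1$. We may therefore apply it in the same way to $\chi_1,\eta',\eta''$ with $(q,q')=(q_2,q_1)$. Thus the restrictions of $\eta'$ and $\eta''$ to $J$ are $\pm\eta^c$, with the sign $+$ if $\chi_0(-1)=1$.

Now let $\tau$ be a triple in $J$. For $\chi$ of class $c$, the function $G_\tau(\chi,\eta^c)-H_\tau(\chi)$ is a polynomial of degree at most two in the coordinates at the odd primes. We have shown that it vanishes whenever $\chi$ differs from $\chi_0$ in at most two of these coordinates. Expanding it as a multilinear polynomial about $\chi_0$, we see that all its coefficients vanish. This proves \eqref{eq:one vector}.

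Next we compare the four classes. We claim that
\begin{align}\label{eq:glue}
\xi_j=\eta_j^1\eta_j^3\eta_j^5\eta_j^7\quad\text{is independent of } j\in J,
\end{align}
where the superscripts denote classes. Let $q\in\{3,5,7,11,13\}$, and call a class $j$ modulo $q$ \emph{free} if $q\nmid N_j$. Let $i,j\in J$ lie in the same free class, with $q^2\nmid i-j$. By \eqref{eq:size J}, there is an $r\in J$ with $q\nmid(r-i)N_r$. For $\tau=(i,j,r)$ we then have $q\nmid u_1u_2$ and $v_q(u_3)=1$.

Sum \eqref{eq:one vector} over the eight sign characters that are trivial at all odd primes other than $q$, using for each the vector of its class. The right side sums to zero, because $H_\tau$ has degree at most two. By \eqref{eq:Phi}, changing $z_3$ changes $\Phi$ by $z_0+z_1+z_2$. So the two characters $\chi$ of class $c$ contribute to the left side the element $z\in\mathbb{F}_2$ given by $(-1)^z=\chi(-u_1u_2)\eta_i^c\eta_j^c$. The product of $\chi(-u_1u_2)$ over the four classes is $1$. Hence $\xi_i=\xi_j$.

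We use \eqref{eq:size J} three more times. First, $k/q-k/q^2-2>0.06k$, so the elements of $J$ in a free class modulo $q$ are not all congruent modulo $q^2$. Thus $\xi$ is constant on them. Second, $k/15-1>0.06k$, so every free class modulo $3$ meets every free class modulo $5$ inside $J$. Thus $\xi$ is constant on $\{j\in J:15\nmid N_j\}$. Third, $14k/(15q)-2>0.06k$, so every free class modulo $q\in\{7,11,13\}$ meets this set. Every $j\in J$ lies in some free class, since $15015\nmid N_j$. This proves \eqref{eq:glue}.

Replacing $\eta^7$ by $-\eta^7$ does not affect \eqref{eq:one vector}, so we may assume that $\xi_j=1$ on $J$. Then, for each $j\in J$, the function $c\mapsto\eta_j^c$ is a sign times a character modulo $8$.

Finally, let $p\in\PP$, let $c$ be its class modulo $8$, and let $\chi$ match $p$. By \eqref{eq:one vector} and Lemma \ref{lem:GH}(ii), we have $G_\tau(\chi,\eta^c)=G_\tau(\chi,\eta(p))$ for the triples $\tau$ in $J$ that are good at $p$. By Lemma \ref{lem:divide d}, the prime $p$ divides no term. Since $(p-9)/4>0.06k$, for $i,j\in J$ with $p\nmid i-j$ every pattern in Lemma \ref{lem:patterns} occurs with some $r\in J$. Lemma \ref{lem:signs}(i) now shows that $\eta^c\eta(p)$ is constant on $J$. As $N_j\equiv n\pmod p$, it follows from \eqref{eq:factor} that $\eta_j^c\leg{e_j}{p}\leg{\alpha_j}{p}$ is independent of $j\in J$. Quadratic reciprocity completes the proof. \qed

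\section{The proof of Theorem \ref{thm:main}}\label{sec:proof}

Let $\mathcal A=\{\alpha_j:j\in J\}$, and let $B(u)$ be the number of elements of $\mathcal A$ that are at most $u$. Put
\begin{align*}
Q=0.018\,k^2/L^2.
\end{align*}

\begin{proposition}\label{prop:few}
\textup{(i)} Any two distinct elements of $\mathcal A$ have product greater than $50000$, and $B(632)\leq4$.

\textup{(ii)} We have $B(k^{1/4})\leq10$.

\textup{(iii)} We have $B(k/(12L))\leq4L$, $B(Q/20)\leq2.5L^2$, and $B(Q)\leq8.7L^2$.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{thm:main} assuming Proposition \ref{prop:few}]
When $k=15000$ we have $L=9.6158\ldots$ and $\log Q=10.6874\ldots$. Let $t\geq0$ be the amount by which $\log Q$ exceeds the latter number. Since $dt/dL=2-2/L$, we have
\begin{equation}\label{eq:t}
\begin{gathered}
L\leq\log15000+0.56t,\\
8.7L^2/k\leq0.054e^{-0.44t},\qquad 522L^2/Q\leq1.11e^{-0.88t}.
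\end{gathered}
\end{equation}
Define
\begin{align*}
D=\frac1k\sum_{j\in J,\ \alpha_j\leq Q}\log\frac Q{\alpha_j}.
\end{align*}
By \eqref{eq:size J}, Lemma \ref{lem:average}, and \eqref{eq:t},
\begin{align}\label{eq:lower}
D\geq0.94\log Q-L+3\geq3.43+0.38t.
\end{align}
We obtain a contradiction by bounding $D$ from above.

Let $\beta=\min\mathcal A$, and let $D_0$ be the contribution to $D$ of the indices with $\alpha_j=\beta$. Each value $\alpha$ occurs at most $k/\alpha+1$ times. Hence $D\leq D_0+D_1+D_2+D_3$, where
\begin{align*}
D_1=\sum_{\alpha\leq Q}\frac{\log(Q/\alpha)}{k},\quad D_2=\sum_{\alpha\leq Q/20}\frac{\log(Q/\alpha)}\alpha,\quad D_3=\sum_{Q/20<\alpha\leq Q}\frac{\log(Q/\alpha)}\alpha,
\end{align*}
and $\alpha$ runs over $\mathcal A\setminus\{\beta\}$. Suppose that all these $\alpha$ exceed $T$, and put $\mu=\max(0,10.69-\log T)$. Then $\log(Q/\alpha)\leq\mu+t$, and Proposition \ref{prop:few} gives
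\begin{align}
D_1&\leq0.054e^{-0.44t}(\mu+t)\leq0.054(\mu+0.84),\label{eq:D1}\\
D_2&\leq(\mu+t)\Big(\frac{10}T+\frac{4L}{\max(T,k^{1/4})}+\frac{2.5L^2}{\max(T,k/(12L))}\Big),\label{eq:D2}\\
D_3&\leq\frac{26.1L^2}{\max(T,Q/20)}.\label{eq:D3}
\end{align}

\emph{The case $\beta\leq19$.} As a function of $k$, each fraction above that involves a maximum is largest when the two entries of the maximum are equal. For $2631\leq T\leq50000$, this happens at $L=4\log T$, at some $L\leq\log T+5.3$, and at some $L\leq0.56\log T+5.31$, respectively. Therefore
\begin{align*}
D_2&\leq(\mu+t)\frac{10+16\log T+2.5(\log T+5.3)^2}T,\\
D_3&\leq\frac{26.1(0.56\log T+5.31)^2}T.
\end{align*}
By Proposition \ref{prop:few}(i), we may take any $T\leq50000/\beta$. The value $\beta$ occurs at most $0.305k$ times if $\beta=1$, by Lemma \ref{lem:ones}. It occurs at most $7k/27+2<0.26k$ times if $\beta=3$, by \eqref{eq:nm}, and at most $k/\beta+1$ times in general. We obtain the following upper bounds.
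\begin{center}
\small
\begin{tabular}{c|c|c|c|c|c}
$\beta$ & $T$ & $D_0$ & $D_1$ & $D_2$ & $D_3$\\ \hline
$1$ & $50000$ & $3.27+0.305t$ & $0.05$ & $0.017t$ & $0.07$\\
$3,5,7$ & $7142$ & $2.50+0.260t$ & $0.15$ & $0.17+0.092t$ & $0.39$\\
$11\leq\beta\leq19$ & $2631$ & $0.76+0.091t$ & $0.20$ & $0.62+0.217t$ & $0.94$
\end{tabular}
\end{center}
In each row $D\leq3.39+0.36t$, which contradicts \eqref{eq:lower}.

\emph{The case $\beta\geq21$.} Here $D_0\leq0.37+0.048t$. By Proposition \ref{prop:few}(i) we may take $T=223$, so $D_1\leq0.34$ by \eqref{eq:D1}. At most three elements of $\mathcal A\setminus\{\beta\}$ are at most $632$, and they contribute at most $0.08+0.014t$ to $D_2$. Let $D_2'$ be the rest of $D_2$. By \eqref{eq:t} and \eqref{eq:D3},
\begin{align}\label{eq:last case}
D\leq0.79+0.062t+1.11e^{-0.88t}+D_2'.
\end{align}

The sum $D_2'$ runs over at most $2.5L^2$ odd integers greater than $632$, so
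\begin{align*}
D_2'\leq(4.25+t)\cdot\frac12\log\Big(1+\frac{5L^2}{632}\Big)\leq(4.25+t)(0.275+0.025t).
\end{align*}
For the last step, note that the derivative of $\frac12\log(1+5L^2/632)$ with respect to $L$ is always less than $0.0445$. The resulting bound in \eqref{eq:last case} is convex in $t$. It is less than $3.1$ at $t=0$, and less than $4.9$ at $t=5$. This contradicts \eqref{eq:lower} for $0\leq t\leq5$.

If $t>5$, then $L>12.36$. Splitting the sum at $k^{1/4}$ and $k/(12L)$ as in \eqref{eq:D2}, we get
\begin{align*}
D_2'\leq\frac{10+16\log632}{632}(4.25+t)+\frac{30L^3}k\log\frac{0.216k}L\leq0.18(4.25+t)+2.02,
\end{align*}
since the second summand decreases with $k$. Hence $D\leq3.6+0.242t$, which contradicts \eqref{eq:lower} for $t>5$.
\end{proof}

It remains to prove Proposition \ref{prop:few}. For part (i) we need the following lemma.

\begin{lemma}\label{lem:platt}
Let $\chi$ be a real primitive Dirichlet character of conductor $q$, where $1<q\leq400000$. Then $\chi$ is not identically $1$ or identically $-1$ on $\PP$.
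\end{lemma}
\begin{proof}
Put $h=\frac12\log3$, $\omega=\pi/h$, and $x=k/\sqrt3$. Let $w(u)=\cos^2(\omega u/2)$ for $|u|\leq h$, and let $w(u)=0$ otherwise. Then
\begin{align*}
W(s)=\int w(u)e^{su}\,du=\frac{\omega^2\sinh(hs)}{s(s^2+\omega^2)}=h\prod_{m\geq2}\Big(1+\frac{s^2}{m^2\omega^2}\Big).
\end{align*}
The function $g(u)=u^{-1/2}w(\log(u/x))$ is supported on $[k/3,k]$. The explicit formula reads
\begin{align}\label{eq:explicit}
\sum_m\Lambda(m)\chi(m)g(m)=-\sum_\rho x^{\rho-1/2}W(\rho-1/2),
\end{align}
where $\rho$ runs over all zeros of $L(s,\chi)$. The trivial zeros contribute at most $h\sum_{m\geq0}(k/3)^{-1/2-m}<0.01$ in absolute value. For real $\sigma\geq8$, the Hadamard factorization \cite[Chapter 12]{Dav} gives
\begin{align*}
Z(\sigma):=\sum_{\rho\text{ nontrivial}}\operatorname{Re}\frac1{\sigma-\rho}\leq\frac12\log\frac{q(\sigma+1)}{2\pi}+0.003.
\end{align*}
All the terms of $Z(\sigma)$ are positive. We have $Z(8)<6.64$ and $Z(250)<8.3$.

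For real $v$, the quantity $|W(i\omega v)|/h$ is at most $e^{-0.6v^2}$ if $|v|\leq2$, and at most $1/(\pi|v|(v^2-1))$ if $|v|\geq2$. In both cases it is at most $1/(1+0.6v^2)$. Hence $|W(i\gamma)|\leq h/(1+(\gamma/7.5)^2)$, and the zeros on the critical line contribute at most $7.5hZ(8)<27.4$ to \eqref{eq:explicit}.

Platt \cite[Theorem 7.1]{Platt} verified, for $q\leq400000$, that all nontrivial zeros of height at most $10^8/q$ lie on the critical line. So any other nontrivial zero has $|\gamma|>250$, where $\gamma=\operatorname{Im}\rho$. For such a zero,
\begin{align*}
|W(\rho-1/2)|\leq\frac{34}{|\gamma|^3}\leq\frac{68}{249\cdot250}\operatorname{Re}\frac1{250-\rho}.
\end{align*}
These zeros therefore contribute at most $0.01\sqrt x$.

By \eqref{eq:RS1}, the proper prime powers contribute at most $1.43\sqrt3<2.48$ to the left side of \eqref{eq:explicit}. By \eqref{eq:RS1}, \eqref{eq:RS2}, and partial summation,
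\begin{align*}
\sum_{p\in\PP}g(p)\log p&\geq\int g(u)\,du-0.03\int u|g'(u)|\,du\\
&\geq\sqrt x\,\big(h-0.03(2+h/2)\cosh(h/2)\big)>0.47\sqrt x.
\end{align*}
If $\chi$ were identically $1$ or $-1$ on $\PP$, we would get $0.46\sqrt x<30$. But $\sqrt x>93$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:few}]
For each $\alpha\in\mathcal A$, choose $j\in J$ with $\alpha_j=\alpha$. Put $\epsilon_\alpha=\epsilon_j$ and $\psi_\alpha(m)=\kappa_j(m)\leg m\alpha$. Then $\psi_\alpha$ is a real character modulo $8\alpha$, and the odd part of its conductor is $\alpha$. By Proposition \ref{prop:characters}, the functions $\epsilon_\alpha\psi_\alpha$ all agree on $\PP$, where they take the values $\pm1$.

(i) For $\alpha\neq\alpha'$, the character $\psi_\alpha\psi_{\alpha'}$ is nonprincipal and constant on $\PP$. Lemma \ref{lem:platt} gives $8\alpha\alpha'>400000$. If the two characters $\kappa_j$ are equal, it gives $\alpha\alpha'>400000>632^2$. There are four characters modulo $8$, so $B(632)\leq4$.

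(ii) By (i) we may assume $k^{1/4}>632$, so that $L>25.7$. We use the large sieve in the form of \cite[Th\'eor\`eme 8]{Bom}. If the numbers $c_m$ are supported on $N$ consecutive integers, and vanish whenever $m$ has a prime factor at most $R$, then
\begin{align*}
\sum_{q\leq R}\log\frac Rq\sum_{\substack{\chi\bmod q\\ \chi\text{ primitive}}}\Big|\sum_mc_m\chi(m)\Big|^2\leq(N+R^2)\sum_m|c_m|^2.
\end{align*}
Take $R=\sqrt{k/3}$. Let $c_m$ be the common value of $\epsilon_\alpha\psi_\alpha(m)$ for $m\in\PP$, and let $c_m=0$ otherwise. Keeping the primitive characters that induce the $\psi_\alpha$ with $\alpha\leq k^{1/4}$, we get
\begin{align*}
B(k^{1/4})\,(L/4-2.63)\leq(k+1)/|\PP|\leq1.57L.
\end{align*}
Thus $B(k^{1/4})<11$.

(iii) We use the smoothed P\'olya--Vinogradov inequality (compare \cite{LPS}). Let $w(m)=\max(0,1-|m-m_0|/Y)$, where $m_0$ is real and $Y>0$. The function $|\widehat w|$ is the Fourier transform of the same weight centered at zero. So Poisson summation gives, for every integer $q\geq1$,
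\begin{align*}
\sum_{m\neq0}|\widehat w(m/q)|=q\sum_{m\in\mathbb{Z}}\max(0,1-q|m|/Y)-Y\leq q.
\end{align*}
Applying Poisson summation again, we find
\begin{align}\label{eq:PV}
\Big|\sum_{m\in\mathbb{Z}}w(m)-Y\Big|\leq1,\qquad\Big|\sum_{m\in\mathbb{Z}}\chi(m)w(m)\Big|\leq\sqrt q
\end{align}
for every primitive character $\chi$ of conductor $q>1$.

Let $r\in\{1,2\}$, and take $m_0$ and $Y$ to be the midpoint and the length of $((k/3)^r,k^r]$. Then $w\geq1/2$ on this interval. The interval contains at least $M_r=(0.64k/L)^r/r!$ products of $r$ primes from $\PP$. At each such product $m$, the sign $\epsilon_\alpha^r\psi_\alpha(m)$ is independent of $\alpha$. Let $V\in\{2,210\}$, and let $\nu$ be its number of prime factors. Then
\begin{align}\label{eq:square}
\frac12M_rB(u)^2\leq\sum_{\gcd(m,V)=1}w(m)\Big(\sum_{\alpha\leq u}\epsilon_\alpha^r\psi_\alpha(m)\Big)^2.
\end{align}

We expand the square, remove the coprimality conditions by M\"obius inversion, and apply \eqref{eq:PV}. Each diagonal term is at most $Y\varphi(V)/V+2^\nu$. Now let $\alpha\neq\alpha'$, and put $g=\gcd(\alpha,\alpha')$. The conductor of $\psi_\alpha\psi_{\alpha'}$ is $2^e\alpha\alpha'/g^2$ with $e\in\{0,2,3\}$. M\"obius inversion costs a factor of at most $2^{\nu-1}g$ for the odd primes dividing $Vg$, and a further factor of $2$ if $e=0$. So each off-diagonal term is at most $2^{\nu-1}\sqrt8\,u$ in absolute value. This quantity exceeds $2^\nu$ for $u\geq1$, so \eqref{eq:square} gives
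\begin{align*}
B(u)\big(M_r-2^\nu\sqrt8\,u\big)\leq2(1-3^{-r})k^r\,\varphi(V)/V.
\end{align*}
The choices $(r,V,u)=(1,2,k/(12L))$, $(2,210,Q/20)$, and $(2,2,Q)$ give the bounds $3.96L$, $2.48L^2$, and $8.64L^2$, respectively.
\end{proof}

\end{document}
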